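# Hyperbolic renormalization and scaling limits for critical skew products with factors in SL(2,ℝ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytic SL(2,ℝ) skew products over a circle rotation whose angle $\alpha$ has a periodic continued fraction. For factors of acceleration one, including the almost Mathieu family, renormalization reduces modulo conjugacy to a diffeomorphism of an explicit three-manifold. We prove that its critical set is compact and uniformly hyperbolic. This gives universal two-parameter scaling limits for every rotation number in $\mathbb Q(\alpha)$, and proves a conjecture of Koch once nonlinear parameters and $x$-dependent frames are admitted. We determine when these two modifications can be dropped, and show that in general neither can. The proofs use no computer estimates.

## 1. Introduction

Let $\alpha$ be irrational. A *factor* is a real analytic function $A:\mathbb R/\mathbb Z\to{\rm SL}(2,\mathbb R)$. Iterating the skew-product map $(x,v)\mapsto(x+\alpha,A(x)v)$ produces the products
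$$A^{*q}(x)=A(x+(q-1)\alpha)\cdots A(x+\alpha)A(x).$$
We write $L(A)$ for their Lyapunov exponent and, if $A$ is homotopic to a constant, $\varrho(A)$ for the fibered rotation number. The basic example is the almost Mathieu (AM) family
$$A((E,s),x)=\begin{bmatrix}E-2\lambda\cos2\pi(x+\xi)&-1\\1&0\end{bmatrix},\qquad\lambda=e^s.$$
For $\lambda=1$, the exponent $L$ vanishes exactly on the spectrum $\Sigma$ of the associated Schrödinger operator [7]. As $E$ increases, $\varrho$ decreases continuously from $1/2$ to $0$. It is locally constant exactly off $\Sigma$, and there $2\varrho\in\mathbb Z+\alpha\mathbb Z$ [2,3].

Let $p_n/q_n$ be the convergents of $\alpha$. For the inverse golden mean and rational $\varrho\in[0,1/2]$, Koch [15, Conjecture 1.1] conjectured that the limits
$$\lim_{n\to\infty}\Lambda^{-n}A^{*q}\bigl(\beta_*+CM^{-n}\beta,\ \alpha^{\ell n}x\bigr)\Lambda^n,\qquad q=p_{\ell n},\ q_{\ell n},\tag{1.1}$$
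exist and are universal. This concerns transversal two-parameter families, in a large class containing the AM factors with $\xi=\alpha/2$, near a critical point $\beta_*$ with rotation number $\varrho$. The matrices $\Lambda,C,M$ are constant, and the eigenvalues of $M$ are the expanding eigenvalues of a renormalization (RG) transformation.

With computer assistance, Koch constructed periodic orbits associated with $\varrho=0,1/4,1/2$ [14,15]. He proved convergence for the one-parameter family $E=0$, $\xi=\alpha/2-1/4$ and its anti-reversible perturbations. He also showed that the expanding eigenvalue there is at least $\alpha^{-3}$, and conjectured equality. His later paper [16] treats large coupling and proposes extending the conjecture to periodic rotation numbers in $\mathbb Q(\alpha)$. The corresponding self-similarity of $\Sigma$ was studied numerically by Koch and Kocić [13]. The recent account [17] reports no complete proof of self-similarity for the Hofstadter butterfly.

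Here we treat all rotation numbers in $\mathbb Q(\alpha)$, all periodic $\alpha$, and factors that need not be close to AM.

The closest antecedent of our method is the monodromization of Buslaev and Fedotov [6]. They found that renormalizing Harper's equation leads to an invariant two-parameter family of trigonometric matrices. We reach such a family by Birkhoff's gluing method for $q$-difference equations [1], combined with Avila's global theory [12]. The use of monotonicity goes back to Deift and Simon [4] and to Avila and Krikorian [8]. The new ingredients are the compactness of the critical set, an area form that scales exactly, and a strict expansion estimate. Together they force hyperbolicity.

## 2. Main results

From now on $\alpha\in(0,1)$ has a purely periodic continued fraction, and $\Gamma=\mathbb Z+\alpha\mathbb Z$. If $k$ is an even multiple of the period, then $\eta=p_{k-1}-q_{k-1}\alpha\in(0,1)$ satisfies $\eta\alpha=q_k\alpha-p_k$. So multiplication by $\eta$ is an automorphism of $\Gamma$ with determinant $1$. We fix $k$ such that it is the identity modulo $2\Gamma$. For the inverse golden mean we take $k=6$, so $\eta=\alpha^6$.

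A *cocycle* is a family $A=(A_\gamma)_{\gamma\in\Gamma}$ of holomorphic ${\rm SL}(2,\mathbb C)$-valued functions on a strip $|\Im x|<h\le\infty$, real on $\mathbb R$, with $A_{\gamma+\delta}(x)=A_\gamma(x+\delta)A_\delta(x)$. A factor defines the cocycle $A_{m+n\alpha}=A^{*n}$. Conjugacy and renormalization are defined by
$$A^Z_\gamma(x)=Z(x+\gamma)^{-1}A_\gamma(x)Z(x),\qquad(\mathfrak RA)_\gamma(x)=A_{\eta\gamma}(\eta x).$$
Unless stated otherwise, $Z$ is holomorphic on the strip, real on $\mathbb R$, and has determinant $1$. The components $\gamma=-1$ and $\gamma=\alpha$ of $\mathfrak R^nA$ are the rescaled products appearing in (1.1).

Let $\Delta^s_\gamma={\rm diag}(d_\gamma,1/d_\gamma)$, where
$$d_{m+n\alpha}(x)=(-1)^n\exp\bigl(n[s-2\pi i(x+n\alpha/2)]\bigr).$$
An *end* of $A$ is a holomorphic ${\rm SL}(2,\mathbb C)$-valued function $W$ on a strip $0<h'<\Im x<h$ such that $A^W=\Delta^s$ for some real $s>-2\pi h'$. We allow $h$ to be decreased for this purpose. We call $A$ *critical* if $L(A)=s=0$.

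Denote by $\mathcal A_\xi$ the class of factors $A$, homotopic to a constant, for which $A(\cdot+\alpha/2-\xi)$ has an end. It contains the AM factors with phase $\xi$. Every factor homotopic to a constant that is critical with acceleration one in the sense of [12] belongs to some $\mathcal A_\xi$ (Subsection 3.1).

**Theorem 2.1.** *There is a real analytic three-manifold $Y$ of conjugacy classes of entire cocycles with the following properties.*

*(a) Every factor in $\mathcal A_{\alpha/2}$ is conjugate to a cocycle representing a point $y\in Y$, and $y$ depends analytically on parameters.*

*(b) $\mathfrak R$ induces an analytic diffeomorphism of $Y$ with $s\circ\mathfrak R=s/\eta$. On $Y_0=\{s=0\}$ it multiplies an area form by $1/\eta$.*

*(c) The set $K\subset Y_0$ of critical points is compact and invariant. There are $C,\kappa>1$ and a continuous invariant splitting $T_KY_0=E^s\oplus E^u$ with*
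$$\|D\mathfrak R^n|E^s\|\le C\kappa^{-n},\qquad\|D\mathfrak R^n|E^u\|\ge C^{-1}(\kappa/\eta)^n.$$

*(d) The points of $K$ with a given rotation number modulo $\Gamma$ form one stable curve, or two that are exchanged by conjugacy with $S={\rm diag}(1,-1)$.*

An analytic two-parameter family in $\mathcal A_\xi$ is *transversal* at a critical point $\beta_*$ if, after translation to phase $\alpha/2$, its image in $Y$ is transversal to the stable curve. We shall see that the AM family is transversal at all its critical points.

**Theorem 2.2.** *Let $\varrho,\xi\in\mathbb Q(\alpha)$. There exist an integer $\ell\ge1$, a map*
$$M(t_1,t_2)=(\mu_1t_1+ct_2^{\,j},\ \mu_2t_2),\qquad\mu_1>\mu_2=\eta^{-\ell},$$
*with $c=0$ unless $\mu_1=\mu_2^j$, and an analytic family $P(t)$ of entire cocycles, defined on a neighborhood $U$ of $0\in\mathbb C^2$, for which the following holds. Let $A(\beta)$ be a family in $\mathcal A_\xi$ that is transversal at a critical point $\beta_*$ with rotation number $\varrho$. Then there are an analytic chart $H$ with $H(0)=\beta_*$, and conjugacies $Z_n(t)$ of determinant $\pm1$, analytic in $t$, such that*
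$$\bigl[\mathfrak R^{\ell n}A\bigl(H(M^{-n}t)\bigr)\bigr]^{Z_n(t)}\longrightarrow P(t),\tag{2.1}$$
*locally uniformly in $(t,x)\in U\times\mathbb C$. The limit parametrizes the unstable manifold of a fixed point of $\mathfrak R^\ell$ in $K$.*

The next theorem says when (2.1) takes the form (1.1). It involves a matrix $\Lambda\in{\rm SL}(2,\mathbb R)$ attached to $(\varrho,\xi)$ in Subsection 6.1. Let $\nu$ be its spectral radius.

**Theorem 2.3.** *(a) If $\mu_1<\mu_2^2$, then $M$ is linear and $H$ can be taken affine. Otherwise the transversal AM families $A(E+bs^2,s)$, $b\in\mathbb R$, have no common limit (2.1) with $H$ affine and $M={\rm diag}(\mu_1,\mu_2)$.*

*(b) If $\nu^2<\mu_2$, then after a fixed conjugacy of $P$ one can take $Z_n=C\Lambda^n$ with $C$ constant, and (2.1) holds on all of $\mathbb C^2\times\mathbb C$. Otherwise there are two critical factors in $\mathcal A_\xi$ with rotation number $\varrho$ for which the traces of $\mathfrak R^{\ell n}A$ have no common limit. So constant frames do not suffice.*

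*(c) If $\varrho=0$, then $\mu_1\ge\mu_2^2$. If in addition $\xi=0$, then $\nu^2\ge\mu_2$.*

By (a) and (c), the conjectured form (1.1) fails at $\varrho=0$, if convergence is understood to be locally uniform. In the case treated in [15], it holds with both parameters.

**Theorem 2.4.** *Let $\alpha$ be the inverse golden mean, and consider the AM family with $\xi=\alpha/2-1/4$. There are a rotation $\Lambda$ and a number $\mu_1>\alpha^{-6}$ such that*
$$\Lambda^{-n}A^{*q}\bigl((\mu_1^{-n}E,\alpha^{6n}s),\ \alpha^{6n}x\bigr)\Lambda^n,\qquad q=p_{6n},\ q_{6n},$$
*converge locally uniformly in $(E,s,x)\in\mathbb C^3$. The expanding eigenvalue in [15, Theorem 2.2] equals $\alpha^{-3}$.*

**Corollary 2.5.** *Let $\lambda=1$, and let $E_*\in\Sigma$ have rotation number $\varrho_*\in\mathbb Q(\alpha)$. Then the sets $\mu_1^n(\Sigma-E_*)$ converge in the sense of Kuratowski. The functions $\mu_2^nL(E_*+\mu_1^{-n}t)$ and $\mu_2^n[\varrho(E_*+\mu_1^{-n}t)-\varrho_*]$ converge locally uniformly on $\mathbb R$.*

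**Remark 1.** We do not compute $\mu_1$, for which algebraic values are conjectured in [13]. Nor do we decide for which $\varrho$ the inequality $\nu^2<\mu_2$ holds when $\xi=\alpha/2$. Hyperbolicity is proved on conjugacy classes, not in the Banach space of pairs used in [15].

## 3. Normal forms

### 3.1. Ends

The function $\epsilon\mapsto L(A(\cdot+i\epsilon))$ is even and convex. Its slope divided by $2\pi$ is the acceleration. Where this function is positive and locally affine, $A(\cdot+i\epsilon)$ is uniformly hyperbolic [12].

Suppose that a factor is uniformly hyperbolic with acceleration one at some height. On a thin strip there, its invariant directions are holomorphic. So it is conjugate to a diagonal factor whose expanding entry has winding number $-1$. Since $\alpha$ is Diophantine, this entry is cohomologous to a constant multiple of $e^{-2\pi ix}$. Hence a real translate of $A$ has an end. All steps are analytic in parameters. The phase $\xi$ is determined modulo $\Gamma$, so it is locally constant along families in $\mathcal A_\xi$.

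The same construction works on a disk around $z=e^{2\pi ix}=0$ if $zA$ is holomorphic there and has nonzero trace at $z=0$. It then gives an end that is holomorphic at $z=0$.

Along an end we have $L(A(\cdot+i\epsilon))=s+2\pi\epsilon$. By convexity, a critical factor therefore satisfies
$$L(A(\cdot+i\epsilon))=2\pi|\epsilon|.\tag{3.1}$$

A conjugacy between $\Delta^s$ and $\Delta^{s'}$ on an upper half-plane is a constant diagonal matrix, and $s=s'$. Indeed, it is $1$-periodic. Under $x\mapsto x+\alpha$ its off-diagonal entries change by factors of constant modulus $\ne1$ on high horizontal lines, so they vanish. Its diagonal entries change by positive constants, so their Fourier series reduce to the constant term.

A cocycle has *degree zero* if its restriction to $\mathbb R$ lifts to a cocycle in the universal cover of ${\rm SL}(2,\mathbb R)$. This property is preserved by conjugacies and by $\mathfrak R^{\pm1}$. If $A_1=\pm\mathbf 1$, it says that $A_\alpha$ is homotopic to a constant.

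### 3.2. An explicit family

Let $\mathcal M$ be the manifold of all $(\lambda,\sigma,a,w)$ with $\lambda>0$ and $w^2+\sigma^2a^2=1+\sigma^2$. With $\tau=\sqrt{\lambda^2+\sigma^2}$, put
$$N_\circ(x)=\begin{bmatrix}(\tau+\lambda)(a-\cos2\pi x)&-w+\sigma\sin2\pi x\\ w+\sigma\sin2\pi x&(\tau-\lambda)(a+\cos2\pi x)\end{bmatrix}.\tag{3.2}$$
This matrix has determinant $1$. A *normal form of the first kind* is the cocycle with $N_1=\mathbf 1$ and $N_\alpha(x)=N_\circ(x+\alpha/2)$. For $\sigma=0$, $w=1$ it is the AM cocycle with $E=2\lambda a$ and $\xi=\alpha/2$. For $\sigma=0$, $w=-1$ it is the conjugate of that cocycle by $S$. By continuity and Subsection 3.1, all these cocycles have degree zero and an end on a half-plane, with $e^s=\lambda$.

Define $\hat A_{m+n\alpha}(x)=(-1)^mA_{m+n\alpha}(x-\alpha/2)$. The matrix ${\rm diag}(e^{\pi ix},e^{-\pi ix})$ conjugates $\hat\Delta^s$ to $\Delta^s$, so this operation and its inverse preserve the existence of ends. The cocycles $\hat N$ are the *normal forms of the second kind*.

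Let $J=\left[\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right]$ and $R_\theta=e^{\theta J}$. For $\sigma\ne0$ write
$$\varepsilon={\rm sgn}\,\sigma,\qquad|\sigma|a+iw=\sqrt{1+\sigma^2}\,e^{i\phi},\qquad m_1=\frac{\tau+\lambda}{|\sigma|},\qquad m_2=\sqrt{1+\sigma^2}+|\sigma|,$$
and $D_i={\rm diag}(m_i^{1/2},m_i^{-1/2})$. Then
$$N_\circ(x)=D_1R_{\phi/2-\varepsilon\pi x}D_2^{-2}R_{\phi/2+\varepsilon\pi x}D_1.\tag{3.3}$$
Conjugacy by $D_1R_{\phi/2-\varepsilon\pi(x-\alpha/2)}D_2^{-1}J$ exchanges $m_1$ and $m_2$. It turns $N$ into the normal form of the second kind with parameters
$$\lambda'=\lambda,\qquad\sigma'=-\lambda/\sigma,\qquad\phi'=\phi+\varepsilon\pi\alpha.\tag{3.4}$$
It adds $\varepsilon\alpha/2$ to the rotation number of the factor $N_\circ$.

We define $Y$ by gluing two copies of $\mathcal M$, one for each kind, along $\sigma\ne0$ by (3.4). The result is Hausdorff because $|\sigma\sigma'|=\lambda$.

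### 3.3. Straightening

**Proposition 3.1.** *A cocycle of degree zero with an end is conjugate, on its strip, to a normal form. Locally, the normal form and the conjugacy can be chosen analytic in parameters. Two normal forms are conjugate on $\mathbb C$ only if they represent the same point of $Y$, and the conjugacy is then unique up to sign.*

**Proof.** The solutions of $v(x+1)=A_1(x)v(x)$ are the sections of a vector bundle over an annulus in the variable $z=e^{2\pi ix}$. The frames $W(x)$ and $\overline{W(\bar x)}$ trivialize it near the two boundary circles. Use them to extend it to a bundle $\mathcal V$ on the Riemann sphere, with trivial determinant. In these frames $A_\alpha$ extends with simple poles at $0$ and $\infty$. By the Birkhoff–Grothendieck theorem, $\mathcal V\cong\mathcal O(j)\oplus\mathcal O(-j)$ with $j\ge0$.

*Case $j=0$.* Let $Z$ be the basis of global sections that equals $\mathbf 1$ at $x=0$. It is real by uniqueness. The cocycle $B=A^Z$ has $B_1=\mathbf 1$ and
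$$B_\alpha(x-\alpha/2)=X_0+X_1\cos2\pi x+X_2\sin2\pi x.$$
The residue at $z=0$ gives ${\rm tr}X_1=-2\lambda$ and ${\rm tr}X_2=0$, where $\lambda=e^s$. The identity $\det B_\alpha=1$ says that the $X_i$ are mutually orthogonal for the quadratic form $\det$, of signature $(2,2)$, and that $\det X_1=\det X_2=1-\det X_0$.

If $\det X_1>0$, then $\det X_0\le0$. Scaling $X_0$ to zero is then a homotopy, through matrices of positive determinant, to an antiperiodic loop of half-period $1/2$. Such a loop has odd degree, which is excluded. So $\det X_1=-\sigma^2$, and a constant conjugacy gives $X_1={\rm diag}(-\tau-\lambda,\tau-\lambda)$. Orthogonality yields
$$X_2=\begin{bmatrix}0&b'\\c'&0\end{bmatrix},\qquad X_0=\begin{bmatrix}(\tau+\lambda)a&b\\c&(\tau-\lambda)a\end{bmatrix},\qquad bc'+cb'=0.$$
Here $b'c'=\sigma^2$, and $bc=-1$ if $\sigma=0$. Thus $(b,b')$ and $(c,c')$ are nonzero. A diagonal conjugacy makes their lengths equal, and then $(c,c')=(-b,b')$. This is (3.2). The constant conjugacy is unique up to sign and analytic in the $X_i$.

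*Case $j\ge1$.* Multiply a nonzero section vanishing at $z=0$ by $e^{-\pi ix}$. This gives a solution of $v(x+1)=-A_1(x)v(x)$ that is $O(e^{-\pi|\Im x|})$ in both frames. We may take $v$ real. The function $c=\det(A_\alpha(x)v(x),v(x+\alpha))$ is periodic and bounded, hence constant.

Suppose that $c=0$. Then $A_\alpha v=g\,v(\cdot+\alpha)$ with $g$ rational in $z$. It has as many zeros as poles in $\mathbb C^*$. By reality its orders at $0$ and $\infty$ agree, so both are zero. But a nonzero component of $v$ in the frame $W$ shows that the order at $0$ is $\pm1$. So $c\ne0$.

Put $v_1(x)=A_\alpha(x-\alpha)v(x-\alpha)$ and $Z=|c|^{-1/2}(v_1,\pm v)$, with the sign of $c$. Then $A^Z_1=-\mathbf 1$ and $A^Z_\alpha=\left[\begin{smallmatrix}g&\pm1\\\mp1&0\end{smallmatrix}\right]$ for a rational function $g$ of $z$ with poles only at $0$ and $\infty$. Since $c\ne0$, the first component of $v$ in the frame $W$ has exact order $e^{\pi ix}$. Comparing first components gives
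$$g\sim e^{-\pi i\alpha}d_\alpha(x-\alpha)=-\lambda e^{-2\pi ix}\qquad(z\to0).$$
So $g=E-2\lambda\cos2\pi x$, and $A^Z$ is a normal form of the second kind with $\sigma=0$.

Triviality of a bundle on the sphere is stable, and its normalized sections depend analytically on the transition functions. This gives analytic dependence when $j=0$. When $j\ge1$, first apply the inverse of $A\mapsto\hat A$, which leads back to $j=0$.

By Subsection 3.1, an entire conjugacy between normal forms of the first kind is holomorphic at $z=0,\infty$. So it is constant, and hence $\pm\mathbf 1$. The same follows for the second kind. Finally, a form of the second kind with $\sigma'=0$ cannot be conjugate to one of the first kind. Otherwise nearby forms with $\sigma'\ne0$ would be conjugate to forms of the first kind with $\sigma$ bounded, contradicting (3.4) and uniqueness. **QED**

This proves Theorem 2.1(a). We write $N_y$ for a normal form representing $y$.

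## 4. The RG transformation

### 4.1. Some basic identities

Split $I=[-1,\alpha)$ into $I_-=[-1,0)$ and $I_+=[0,\alpha)$. Put $g=\alpha$ on $I_-$ and $g=-1$ on $I_+$, and let $T(x)=x+g(x)$. This is rotation by $\alpha$ modulo $1+\alpha$. Its first return map to $\eta I$ is $\eta T\eta^{-1}$. The iterates of $\eta I_\pm$ before their return form two towers that tile $I$.

Let $A^{(j)}(x)=A_{T^jx-x}(x)$, and define $L(A)=\lim j^{-1}\int_I\log\|A^{(j)}\|\,dx$. For a lifted cocycle of degree zero, define $\varrho(A)$ in the same way, with the number of turns of a vector in place of the logarithm. Changing the lift changes $\varrho$ by an element of $\Gamma$. Both quantities are conjugacy invariants and have their usual meaning for factors. The towers give
$$L(\mathfrak RA)=L(A)/\eta,\qquad\varrho(\mathfrak RA)=\varrho(A)/\eta.\tag{4.1}$$
Both are continuous in $A$, and $L$ is so at every height. This follows by trivializing the bundle over an annulus, which reduces to $A_1=\mathbf 1$, and using the continuity of $L$ for analytic factors at irrational frequency [11].

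For $\gamma=m+n\alpha$ we have
$$d_\gamma(x)=(-1)^{n+mn}\exp\bigl(n[s-2\pi i(x+\gamma/2)]\bigr).$$
The sign is unchanged under $\gamma\mapsto\eta\gamma$. The Galois conjugate of $\eta$ is $1/\eta$, so $n(\eta\gamma)=n(\gamma)/\eta-c_0\gamma$ for a real constant $c_0$. Therefore
$$d^{\,s}_{\eta\gamma}(\eta x)=d^{\,s/\eta}_\gamma(x)\,\frac{G(x+\gamma)}{G(x)},\qquad G(x)=e^{-c_0sx+\pi ic_0\eta x^2}.$$
So $\mathfrak R$ preserves the existence of ends and replaces $s$ by $s/\eta$. The same argument applies to $\mathfrak R^{-1}$. By Proposition 3.1, $\mathfrak R$ is an analytic diffeomorphism of $Y$.

The set $K$ is closed and invariant. In either chart, if $\lambda=1$ and $\sigma$ is bounded, then $w$ and $\sigma a$ are bounded. Thus $N_\circ={\rm diag}((\tau+1)a,0)+O(1)$, which is uniformly hyperbolic for large $|a|$. So $K\cap\{|\sigma|\le\sigma_0\}$ is compact for every $\sigma_0$. By (3.4), the two sets $\{|\sigma|\le1\}$ cover $Y_0$. Hence $K$ is compact.

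### 4.2. An area form

**Proposition 4.1.** *The form $|\sigma|^{-1}d\sigma\wedge d\phi$ extends to an analytic area form $\omega$ on $Y_0$, and $\mathfrak R^*\omega=\eta^{-1}\omega$.*

**Proof.** The form is invariant under (3.4). Near $\sigma=0$ it equals $-w^{-1}d\sigma\wedge da$. So it extends and never vanishes. To find how it scales, we describe it intrinsically.

For a holomorphic scalar cocycle $c_{\gamma+\delta}(x)=c_\gamma(x+\delta)+c_\delta(x)$, put
$$\langle c\rangle=\int_Ic_{g(x)}(x+ih)\,dx.$$
By the cocycle identity this does not depend on $h$. It vanishes on coboundaries. By the towers it is multiplied by $1/\eta$ under $c_\gamma(x)\mapsto c_{\eta\gamma}(\eta x)$. Call a function *real* if it is entire and real on $\mathbb R$. Then $\langle c\rangle\in\mathbb R$ for real $c$.

Represent a tangent vector $v$ to $Y_0$ by a family of entire cocycles with ends. Put $b_\gamma=A_\gamma^{-1}\dot A_\gamma$ and $u=\dot WW^{-1}$, and write
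$$(\partial\zeta)_\gamma=A_\gamma^{-1}\zeta(\cdot+\gamma)A_\gamma-\zeta.$$
Then $b=\partial u$ on the end, and for any $\zeta$,
$${\rm tr}\bigl(u\,(\partial\zeta)_\gamma\bigr)={\rm tr}(u\zeta)(\cdot+\gamma)-{\rm tr}(u\zeta)-{\rm tr}\bigl(b_\gamma[\zeta+(\partial\zeta)_\gamma]\bigr).\tag{4.2}$$
Let $v'$ be a second tangent vector, with data $b',u'$. Since $b=\partial u$ is real, the functions ${\rm tr}(ub'_\gamma)$ satisfy the cocycle identity modulo real functions. Define $\Omega(v,v')=\Im\langle c\rangle$, where $c$ is any cocycle that agrees with ${\rm tr}(ub')$ modulo real functions. The choice of $c$ does not matter. For normal forms such a $c$ is generated by $c_1=0$ and $c_\alpha={\rm tr}(ub'_\alpha)$, so
$$\Omega(v,v')=\Im\int_{ih}^{1+ih}{\rm tr}(ub'_\alpha)\,dx.\tag{4.3}$$

A parameter-dependent conjugacy conjugates all data, adds a real function to $u$, and adds $\partial\zeta$ with $\zeta$ real to $b'$. By (4.2) this leaves $\Omega$ unchanged. A different choice of end adds to $u$ a solution of $\partial u=0$, which by (4.2) with $\zeta=u'$ contributes a coboundary. So $\Omega$ is well defined on $Y_0$, and $\mathfrak R^*\Omega=\eta^{-1}\Omega$. Taking $\zeta=u'$ in (4.2) also shows that $\Omega$ is antisymmetric.

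Now let $v'=\partial_\phi$ in the first chart. By (3.3),
$$b'_\alpha=\tfrac12\bigl(N_\alpha^{-1}D_1JD_1^{-1}N_\alpha+D_1^{-1}JD_1\bigr).\tag{4.4}$$
Modulo $\partial$ of a real constant, this equals $(\tau/|\sigma|)J$. At $z=0$ the end diagonalizes the leading Fourier coefficient of (3.2). So we may take $W|_{z=0}=R_\vartheta$ with $\vartheta=-\frac i2{\rm arsinh}(\sigma/\lambda)$. Then ${\rm tr}(Ju)|_{z=0}=i\dot\sigma/\tau$, and (4.3) gives $\Omega(v,\partial_\phi)=\dot\sigma/|\sigma|$. Thus $\Omega=\omega$ on a dense set, and everywhere by continuity. **QED**

This proves Theorem 2.1(b).

## 5. Hyperbolicity

### 5.1. Positive quadratic forms

**Lemma 5.1.** *A critical cocycle of degree zero with $A_1=\pm\mathbf 1$ preserves no real analytic field of lines or of conformal structures on $\mathbb R$.*

**Proof.** Otherwise it is analytically conjugate, on $\mathbb R/2\mathbb Z$, to a real triangular factor or to a rotation-valued factor of degree zero. In both cases $L(A(\cdot+i\epsilon))$ is constant for small $\epsilon$. This contradicts (3.1). **QED**

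Consider functions $f$ on $I$, with values in the positive semidefinite matrices, whose restrictions to $I_\pm$ extend holomorphically to the complex $1$-neighborhoods of $I_\pm$. Let $|f|$ be the supremum norm on $I$, and $\|f\|$ the one on these neighborhoods. Define
$$(\mathcal T_nf)(x)=\sum_jA^{(j)}(\eta^nx)^\top f(T^j\eta^nx)\,A^{(j)}(\eta^nx),$$
where $j$ runs from $0$ up to, but not including, the return time of $\eta^nx$ to $\eta^nI$.

Let $A=A[0],A[1],\dots$ be entire cocycles as in Lemma 5.1, with $A[n+1]=(\mathfrak RA[n])^{Z_n}$. Assume that the $A[n]$ and $Z_n$ lie in fixed compact sets of such cocycles and conjugacies. Let $\Psi_n$ be the composed conjugacy from $\mathfrak R^nA$ to $A[n]$, and put $f_n=\Psi_n^\top(\mathcal T_nf)\Psi_n$.

**Lemma 5.2.** *If $|f|=1$ and $\|f\|\le C_0$, then for all $n\ge n_0$,*
$$f_n\ge c|f_n|\mathbf 1\ \text{ on }I,\qquad|f_n|\ge c(\kappa/\eta)^n.$$
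*The constants $n_0$, $c>0$ and $\kappa>1$ depend only on $C_0$ and the compact sets.*

**Proof.** Each summand involves an affine map of slope $\eta$ from $I_\pm$ into $I_-$ or $I_+$, and the images tile $I$. Positivity gives $C^{-1}|f_n|\le|f_{n+1}|\le C|f_n|$. The norm $\|f_{n+1}\|$ is controlled by the values of $f_n$ on the $\eta$-neighborhoods. So the two-constants theorem gives
$$\|f_{n+1}\|\le C\|f_n\|^{1-\theta}|f_n|^\theta$$
for some $\theta\in(0,1)$. Hence $\|f_n\|/|f_n|$ stays bounded. All $f_n/|f_n|$ thus lie in a set $\mathcal B=\{|f|=1,\ \|f\|\le C_1\}$, which is compact for $|\cdot|$.

Let $\Phi(f)=\int_I\sqrt{\det f}\,dx$, which is invariant under conjugacy. Minkowski's inequality states that $\sqrt{\det(X+X')}\ge\sqrt{\det X}+\sqrt{\det X'}$ for positive semidefinite $2\times2$ matrices, with equality only if they are linearly dependent. It shows that $\eta^n\Phi(\mathcal T_nf)$ is nondecreasing in $n$.

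We claim that this sequence is not constant if $f\in\mathcal B$. Suppose it is. Then, for every $n$, the summands of $\mathcal T_nf$ are pairwise dependent. Let $I_0$ be the interior of one of $I_\pm$ on which $f\not\equiv0$, and let $\gamma\in\Gamma$ be such that $I_0\cap(I_0-\gamma)$ is nonempty. On this interval, $x+\gamma=T^mx$ for a fixed $m$. For large $n$, some floor of a tower lies in this interval and has its $m$-th image in the same tower. So $A_\gamma(x)^\top f(x+\gamma)A_\gamma(x)$ and $f(x)$ are dependent on that floor, and by analyticity on the whole interval.

The projective class of $f$, continued across its zeros, therefore extends to an invariant analytic field on $\mathbb R$. The set where it is degenerate is closed and $\Gamma$-invariant, so it is empty or all of $\mathbb R$. This contradicts Lemma 5.1 and proves the claim.

So for some $n$ we have $\eta^n\Phi(\mathcal T_nf)>\Phi(f)$. In particular $\mathcal T_nf$ is positive definite on some interval. By minimality, all sufficiently late iterates are positive definite on the closures of $I_\pm$. These two properties are open in $(A,f)$ and persist as $n$ grows. By compactness, there are $n_0$ and $\delta>0$ such that for all $n$,
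$$f_{n+n_0}\ge\delta|f_n|\mathbf 1,\qquad\eta^{n_0}\Phi(f_{n+n_0})\ge\Phi(f_n)+\delta|f_n|.$$
Since $\Phi(f_n)\le2|f_n|$, the lemma follows. **QED**

### 5.2. Proof of Theorem 2.1(c)

Apply Lemma 5.2 to the normal forms of points of $K$ with $|\sigma|\le\sigma_0$, where $\sigma_0\ge1$. The conjugacies between them and their renormalizations form a compact set, by Proposition 3.1.

To a tangent vector, with $b_\gamma=N_\gamma^{-1}\dot N_\gamma$, associate the quadratic form $v\mapsto\det(v,b_{g(x)}(x)v)$ at $x\in I$. In either chart consider the vector field
$$V=|\sigma|\partial_\phi=-w\,\partial_a+\sigma^2a\,\partial_w.$$
By (4.4) and continuity, its form $f$ is positive semidefinite, and it is nonzero. By the product rule, $f_n$ is the form of the renormalized family, conjugated by the fixed matrix function $\Psi_n$. It differs from the form $f'_n$ of $D\mathfrak R^nV$ by a coboundary:
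$$f_n-f_n'=B^\top(Q\circ T)B-Q,\qquad B=A[n]^{(1)},$$
where $Q$ is bounded and comes from the parameter derivative of $\Psi_n$.

Such a coboundary cannot be $\ge\delta\mathbf 1$ with $\delta>0$. If it were, then summing along an orbit $v_0,v_1,\dots$ of $B$ would give
$$C(|v_m|^2+|v_0|^2)\ge\delta\sum_{j<m}|v_j|^2.$$
Since $\det B=1$, the sum diverges for at least one basis vector $v_0$. It then grows exponentially at a fixed rate, at every base point. This contradicts $L=0$.

It follows that for $n\ge n_0$,
$$|D\mathfrak R^nV|\ge c'|f_n'|\ge c''|f_n|\ge c'''(\kappa/\eta)^n.\tag{5.1}$$
By Proposition 4.1, $|\det D\mathfrak R^n|\asymp\eta^{-n}$ on $T_KY_0$. So the ratio of the two singular values grows exponentially, uniformly on $K$. This implies a dominated splitting $E^s\oplus E^u$ [10, Theorem A]. Then $\|D\mathfrak R^n|E^u\|\asymp\|D\mathfrak R^n\|$, and
$$\|D\mathfrak R^n|E^s\|\asymp\eta^{-n}/\|D\mathfrak R^n\|\le C\kappa^{-n}.$$
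**QED**

### 5.3. Proof of Theorem 2.1(d)

Along the forward orbit of a point on a stable curve, $L$ and $s$ stay bounded. Both are multiplied by $1/\eta$ at each step, so they vanish. Thus stable curves lie in $K$. The oscillation of $\varrho$ on a stable arc is also multiplied by $1/\eta$, while the arc shrinks. So $\varrho$ is constant on stable curves.

By (5.1), $V\notin E^s$. Since $V$ spans $\ker d\sigma$ in $TY_0$, stable curves are locally graphs over $\sigma$ in each chart. These graphs extend over all $\sigma\in\mathbb R$, because $K\cap\{|\sigma|\le\sigma_0\}$ is compact. In particular the AM family, given by $\sigma=0$ and $w=1$, is transversal.

Follow a stable curve through successive charts. By Subsection 3.2, each change of chart shifts the rotation number of $N_\circ$ by $\alpha/2$, with the same sign as long as we keep our direction. So a curve with rotation number $\varrho$ meets $\{\sigma=0\}$ at points where $N_\circ$ has rotation number $\varrho+j\alpha/2$, for every $j\in\mathbb Z$. The first chart corresponds to even $j$.

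At such points $N_\circ$ is a critical AM factor or its conjugate by $S$, which has the opposite rotation number. If $2\varrho\notin\Gamma$, exactly one of these has rotation number $\varrho$ modulo $1$, by the facts recalled in the introduction. If $2\varrho\in\Gamma$, choose $j$ with $\varrho+j\alpha/2\in\frac12\mathbb Z$. Then there are exactly two: the AM factor at an endpoint of $\Sigma$, and its conjugate by $S$. Since this conjugacy commutes with $\mathfrak R$, the claim follows. **QED**

## 6. Scaling limits

### 6.1. Proof of Theorem 2.2

Put $x_0=\xi-\alpha/2$. Choose $\ell$ such that $(\eta^{-\ell}-1)\varrho$ and $(\eta^{-\ell}-1)x_0$ belong to $\Gamma$, and double it if $2\varrho\in\Gamma$. Let $F=\mathfrak R^\ell$ and $N^\xi_y=N_y(\cdot+x_0)$. A cocycle $B$ is conjugate to its translate by $\delta\in\Gamma$, via $B_\delta$. Hence there are conjugacies $Z(y,\cdot)$, locally analytic in $y$, with
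$$(\mathfrak R^\ell N_y^\xi)^{Z(y,\cdot)}=N^\xi_{Fy}.$$

By (4.1) and Theorem 2.1(d), $F$ preserves each stable curve with rotation number $\varrho$. For $y$ on such a curve, the distance between $F^ny$ and $F^{n+1}y$ decays exponentially. So the curve is the stable manifold of a fixed point $p_*$. If there are two curves, we fix one and conjugate the given family by $S$ when necessary. We define $\Lambda=Z(p_*,0)$.

The eigenvalues of $DF(p_*)$ are $\mu_1$, $\mu_2=\eta^{-\ell}$ and $\mu_3=\mu_2/\mu_1$, with $|\mu_1|>\mu_2$. Moreover $\mu_1>0$. Otherwise the vectors $DF^nV+|\mu_1|^{-1}DF^{n+1}V$ would be bounded, although they are represented by forms whose least eigenvalue tends to infinity. This is excluded by the coboundary argument of Subsection 5.2.

Choose analytic coordinates $(u,s,r)$ at $p_*$ in which the unstable manifold is $\{r=0\}$, the stable manifold is $\{u=s=0\}$, and $F$ acts on the latter by $r\mapsto\mu_3r$. Then $s\circ F=\mu_2s$ and
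$$u\circ F=\mu_1g_0(r)u+\sum_{i\ge1}g_i(r)s^i+O(u^2,us),\qquad g_0(0)=1.$$
Multiplying $u$ by $\prod_{m\ge0}g_0(\mu_3^mr)$ makes $g_0=1$. Let $j=\lfloor\log\mu_1/\log\mu_2\rfloor$. For $i=1,\dots,j$ in turn, add $G(r)s^i$ to $u$, where
$$\mu_1G(r)-\mu_2^iG(\mu_3r)=g_i(r).$$
This can be solved by power series, except for the constant term when $\mu_1=\mu_2^i$. We arrive at
$$u\circ F=\mu_1u+cs^j+O(u^2,us,s^{j+1}),\qquad|r\circ F|\le\theta|r|,\tag{6.1}$$
in a complex neighborhood of $p_*$. Here and below, $\theta<1$ denotes a suitable constant.

Consider an orbit $(u_m,s_m,r_m)$, $0\le m\le n$, with $(u_0,s_0)=M^{-n}t$ and with $t,r_0$ small. Put $t^{(m)}=M^{n-m}(u_m,s_m)$. As long as $|t^{(m)}|\le2|t|$, we have
$$|u_m|\le C(n-m+1)\mu_1^{m-n}|t|,\qquad|s_m|\le\mu_2^{m-n}|t|.$$
Since $\mu_2^{j+1}>\mu_1$, (6.1) then gives $|t^{(m+1)}-t^{(m)}|\le C\theta^{n-m}|t|^2$. By induction these bounds hold for all $m$.

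So the maps $G_n(t,r_0)=F^n(M^{-n}t,r_0)$ are holomorphic and uniformly bounded, hence uniformly Lipschitz on a smaller domain. For $i\le n$,
$$G_n(t,r_0)=G_i(t^{(n-i)},r_{n-i})=G_i(t,0)+O(\theta^i+\theta^{n-i}).$$
Thus $G_n$ converges uniformly to a limit $p(t)=(t+O(|t|^2),0)$ that does not depend on $r_0$, and $F\circ p=p\circ M$.

Let $y(\beta)$ be the image in $Y$ of the given family. By transversality, for a large fixed $n_1$ the map
$$\beta\mapsto M^{-n_1}(u,s)\bigl(F^{n_1}y(\beta)\bigr)$$
is a local diffeomorphism at $\beta_*$. Let $H$ be its inverse. Then
$$F^ny\bigl(H(M^{-n}t)\bigr)\to p(t).\tag{6.2}$$
This proves (2.1) with $P(t)=N^\xi_{p(t)}$. **QED**

**Proof of Corollary 2.5.** For the AM family, $H(\cdot,0)$ parametrizes the line $s=0$. So the curves $t\mapsto F^ny(E_*+\mu_1^{-n}t,0)$ converge locally in $C^1$ to the unstable curve of $p_*$ in $Y_0$. The claims on $L$ and $\varrho$ follow from (4.1) and continuity. The sets converge because $K$ is closed and is a union of stable curves, which are transversal to the limit curve. **QED**

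### 6.2. Affine parameters and constant frames

We prove the positive parts of Theorem 2.3. If $\mu_1<\mu_2^2$, then $c=0$ and
$$M^nH^{-1}\bigl(\beta_*+H'(0)M^{-n}t\bigr)=t+O(\mu_1^n\mu_2^{-2n}).$$
So $H$ can be replaced by its affine part.

Assume now that $\nu^2<\mu_2$. Put $y_m=F^my(H(M^{-n}t))$ and $y_m^0=F^my(\beta_*)$. The bounds above, together with the contraction in $r$, give ${\rm dist}(y_m,y_m^0)=O(\mu_2^{m-n})$. The conjugacy $Z_n(t,x)$ is the product of the initial straightening, evaluated at $\mu_2^{-n}x$, and the factors $Z(y_m,\mu_2^{m+1-n}x)$ for $0\le m<n$.

The $m$-th factor is $\Lambda_m(\mathbf 1+O(\mu_2^{m-n}))$, where $\Lambda_m=Z(y^0_m,0)=\Lambda+O(\theta^m)$. The initial factor has the same form, with $m=-1$. Let $\Pi_n=Z_n(0,0)$. Moving the constant matrices to the left expresses $\Pi_n^{-1}Z_n(t,x)$ as a product of terms
$$\mathbf 1+O\bigl([(\nu+\epsilon)^2/\mu_2]^{\,n-m}\bigr),$$
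with $\epsilon>0$ arbitrarily small. For fixed $i=n-m$, the term converges to $\Lambda^{-i}Z(p(M^{-i}t),\mu_2^{1-i}x)\Lambda^{i-1}$. So $\Pi_n^{-1}Z_n$ converges to an invertible limit that does not depend on the family. We may therefore replace $Z_n$ by $\Pi_n$, at the cost of a fixed conjugacy of $P$.

Finally, $\Pi_n=C\Lambda^n(\mathbf 1+o(1))$ for a constant $C$. For $\nu>1$ this is Levinson's theorem on summable perturbations of diagonal recursions [5]. For $\nu=1$ it holds because $\Lambda^{\pm n}$ grows at most linearly. Applying $\mathfrak R^{\ell i}$ extends convergence from $U$ to $M^iU$, and these sets exhaust $\mathbb C^2$. **QED**

### 6.3. Proof of Theorem 2.4

Here $x_0=-1/4$, $\varrho=1/4$ and $\eta^{-1}=13+8\alpha$, so we can take $\ell=1$. Define
$$(\iota B)_\gamma(x)=(-1)^nJ^{-1}B_{-\gamma}(-x)J,\qquad\gamma=m+n\alpha.$$
This involution commutes with $\mathfrak R$. Substitution into (3.2) shows that it acts on the classes of the $N_y^\xi$ by $(\sigma,a,w)\mapsto(-\sigma,-a,w)$ in both charts.

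For each $s$ it therefore has four fixed points in $Y$. Their rotation numbers are $\pm1/4$ and $\pm1/4+\alpha/2$, which are distinct modulo $\Gamma$. The map $F$ sends fixed points of $\iota$ to fixed points of $\iota$ and preserves the class $1/4+\Gamma$. So it maps the AM point $(0,s)$ to the AM point $(0,s/\eta)$. In particular $p_*$ is the AM point $(0,0)$.

The cocycle $N^\xi_{p_*}$ is fixed by $\iota$. Uniqueness of conjugacies gives $J^{-1}Z(p_*,-x)J=\pm Z(p_*,x)$. At $x=0$ the minus sign would force $\det\Lambda<0$. So $\Lambda$ is a rotation, $\nu=1$, and Subsection 6.2 applies with $\Pi_n=\Lambda^n$.

In Subsection 6.1, take the invariant curve $E=0$ as the $s$-axis. Then $g_i(0)=0$, and we may take $G(0)=0$ at each step. So $c=0$, and the first component of $H^{-1}(E,s)$ is $E\,(c_1+O(|E|+|s|))$ with $c_1\ne0$. Hence $M^nH^{-1}(\mu_1^{-n}E,\mu_2^{-n}s)\to(c_1E,s)$, which gives the asserted convergence.

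Let $\mu\ge\alpha^{-3}$ be Koch's eigenvalue. By [15, Theorem 2.3], the products at $E=0$ converge, in orthogonal frames, to a family that depends nontrivially on $s$, when $s$ is scaled by $\mu^{-1}$ every three steps. If $\mu>\alpha^{-3}$, the convergence just proved would make that limit independent of $s$. So $\mu=\alpha^{-3}$. **QED**

## 7. Obstructions

It remains to prove the negative parts of Theorem 2.3.

### 7.1. Nonlinear parameters

Assume that $\mu_1\ge\mu_2^2$. Let $H$ be the chart for the AM family at $\beta_*$. Put $\Theta=L+|s|+|\varrho-\varrho(\beta_*)|$, using a continuous branch of $\varrho$. Each application of $F$ multiplies $\Theta$ by $\mu_2$.

We have $\Theta(p(t))>0$ for small real $t\ne0$. Otherwise the points $p(M^{-m}t)$ would lie on infinitely many stable graphs in one chart with the same rotation number, whereas there are at most two. Choose a compact annulus around $0$ in $U\cap\mathbb R^2$ that no $M$-orbit can jump across. On it, $\Theta\circ p\ge2\delta$ for some $\delta>0$. By (6.2), if $\beta_n\to\beta_*$ and $\mu_2^n\Theta(\beta_n)<\delta$, then $M^nH^{-1}(\beta_n)$ eventually stays in the disk bounded by this annulus.

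Suppose that the families $A(E+bs^2,s)$ have a common limit under affine scalings. The value $t=(0,\epsilon)$ corresponds to AM parameters
$$\beta_n=\beta_*+\epsilon_n(v_1,v_2)+(bv_2^2\epsilon_n^2,0),\qquad\epsilon_n=\mu_2^{-n}\epsilon,\quad(v_1,v_2)\ne0.$$
The limit determines $v_2$ through its Lyapunov exponent at large height, so $v_2$ does not depend on $b$. By continuity of $L$ and $\varrho$, we can fix $\epsilon>0$, independent of $b$, such that $\mu_2^n\Theta(\beta_n)<\delta$ eventually.

Boundedness of $M^nH^{-1}(\beta_n)$ first forces the term of order $\epsilon_n$ in the first component of $H^{-1}(\beta_n)$ to vanish. This implies $v_2\ne0$ and determines $v_1$. The first component of $M^nH^{-1}(\beta_n)$ is then
$$(\mu_1\mu_2^{-2})^n\epsilon^2\bigl(c_1b+c_2+o(1)\bigr)+c_3n,$$
where $c_1\ne0$ and $c_1,c_2,c_3$ do not depend on $b$. For large $b$ this violates the bound, which is independent of $b$. **QED**

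### 7.2. Variable frames

Assume that $\nu^2\ge\mu_2$. Conjugating $N^\xi_{p_*}$ by a suitable $R_{\pi jx}$ gives a critical factor $A\in\mathcal A_\xi$ with rotation number $\varrho$. It satisfies $(\mathfrak R^\ell A)^Z=A$, where we may assume that $Z(0)$ has eigenvalues $\nu^{\pm1}$.

The conjugacies $\Psi_n$ from $\mathfrak R^{\ell n}A$ to $A$ obey $\Psi_{n+1}(x)=Z(\mu_2^{-n}x)\Psi_n(x)$. Hence $\nu^{-n}\Psi_n(x)\to v\,\psi(x)^\top$, where $v$ is the leading eigenvector of $Z(0)$, and $\psi$ is entire with $\psi(0)\ne0$. Using $\Psi_n^{-1}=J^{-1}\Psi_n^\top J$, we get
$$\nu^{-2n}(\mathfrak R^{\ell n}A)_\gamma(x)\to g_\gamma(x)\,vv^\top J,\qquad g_\gamma(x)=\psi(x+\gamma)^\top A_\gamma(x)J^{-1}\psi(x).$$
If $g_{-1}$ and $g_\alpha$ both vanished identically, then $\ker\psi^\top$ would be an invariant analytic line field. This is excluded by Lemma 5.1.

Let $G(x)=\mathbf 1+\sin(2\pi x)X$, with $X$ real and nilpotent and $v^\top JXv\ne0$. The traces of $(\mathfrak R^{\ell n}A^G)_\gamma(x)$ and $(\mathfrak R^{\ell n}A)_\gamma(x)$ differ by
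$$-2\pi\gamma\,(\nu^2/\mu_2)^n\bigl(g_\gamma(x)\,v^\top JXv+o(1)\bigr).$$
For suitable $\gamma\in\{-1,\alpha\}$ and real $x$, this does not tend to zero. **QED**

### 7.3. The top of the spectrum

Let $A$ be the AM factor with $\lambda=1$, $\xi=0$ and $E=E_0=\max\Sigma$. Apply Lemma 5.2 along its orbit of translated normal forms, with $\eta^\ell$ in place of $\eta$. Take for $f$ the form of $-\partial_E$, which is $v\mapsto v_1^2$ on $I_-$ and zero on $I_+$.

Conjugating the Schrödinger operator by the weight $e^{\vartheta j}$ changes its real part by at most $2\cosh\vartheta-2$ in norm. This is the Combes–Thomas argument, and it gives $L(E_0+\epsilon)\ge c\sqrt\epsilon$ for small $\epsilon>0$.

On the other hand, the factor at energy $E_0+\epsilon$ is $A(\mathbf 1+\epsilon X)$ with $X$ constant and nilpotent. In the frames $\Psi_n$, the renormalized products at this energy are therefore bounded by $C\exp(2\epsilon|f_n|)$. So
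$$\mu_2^nL(E_0+\epsilon)\le C(1+\epsilon|f_n|).$$
Taking for $\epsilon$ a large multiple of $\mu_2^{-2n}$ gives $|f_n|\ge c\mu_2^{2n}$. By the first two inequalities in (5.1), $\mu_1\ge\mu_2^2$. This inequality does not depend on $\xi$.

Next consider the operator
$$(\mathcal Hg)(x)=g(x+\alpha)+g(x-\alpha)+2\cos(2\pi x)g(x)$$
on $C(\mathbb R/\mathbb Z)$. The operator $\mathcal H+2$ is positive. By the Krein–Rutman theorem [9], its spectral radius is an eigenvalue of its adjoint, with a probability measure as eigenvector. By symmetry and interpolation, this radius is at least the spectral radius on $L^2$, which is $E_0+2$.

The Fourier coefficients $\varphi_j$ of this measure satisfy
$$\varphi_{j+1}+\varphi_{j-1}+2\cos(2\pi j\alpha)\varphi_j=E\varphi_j,\qquad E\ge E_0.$$
They are bounded and $\varphi_0=1$, so $E\in\Sigma$ and hence $E=E_0$. Let $v$ be the initial vector of the solution $\Re\varphi$. The sum defining $f_n$ has $O(\mu_2^n)$ terms. Evaluating $f_n(0)$ on $\Psi_n(0)^{-1}v$ and using Lemma 5.2 gives
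$$c\,\mu_2^{2n}\,\|\Psi_n(0)\|^{-2}\le C\mu_2^n.$$
Since $\|\Psi_n(0)\|^{1/n}\to\nu$, we obtain $\nu^2\ge\mu_2$. This completes the proof of Theorem 2.3. **QED**
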